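\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\TMD}{\textsc{TM-Deletion}}
\newcommand{\RTMD}{\textsc{Rooted TM-Deletion}}
\newcommand{\problem}[4]{\begin{mdframed}#1\hfill\textbf{Parameter:} #2\\
\textbf{Input:} #3\\ \textbf{Question:} #4\end{mdframed}}

\title{Hitting Topological Minors in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $n$-vertex graph $G$, an integer $k$ and a family $\F$ of graphs with at most $h$ vertices each, \textsc{Topological Minor Deletion} asks whether at most $k$ vertices of $G$ meet all subdivisions of members of $\F$. Fomin, Lokshtanov, Panolan, Saurabh and Zehavi solved it in time $f(k,h)\cdot n^4$, and Schirrmacher, Siebertz, Stamoulis, Thilikos and Vigny lowered this to $f(k,h)\cdot n^3$. We give a deterministic algorithm with running time $f(k,h)\cdot n$, for a computable function $f$. The rooted version is solved in time $f(k,h)\cdot(n+m)$, where $m$ is the number of edges. In particular, topological minor containment, minor containment and disjoint paths are decidable in linear time for every fixed value of the parameter. The best previous bounds were cubic for the first problem and almost linear for the other two.
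\end{abstract}

\section{Introduction}

For a graph property $\Pi$, the $\Pi$-\textsc{Deletion} problem asks whether a given graph acquires $\Pi$ after the removal of at most $k$ vertices. When $\Pi$ is closed under minors, the work of Robertson and Seymour~\cite{RS95,RS04} gives a cubic algorithm for each fixed $k$. Fomin, Lokshtanov, Panolan, Saurabh and Zehavi~\cite{FLPSZ} extended fixed-parameter tractability to a strictly larger collection of properties, those defined by finitely many forbidden topological minors. Here $H$ is a \emph{topological minor} of $G$ if some subgraph of $G$ is a subdivision of $H$.

\problem{\textsc{Topological Minor Deletion} (\TMD)}{$k+h$}
{A graph $G$, a family $\F$ of graphs with at most $h$ vertices each, and an integer $k$.}
{Is there a set $S$ of at most $k$ vertices such that no member of $\F$ is a topological minor of $G-S$?}

The algorithm of~\cite{FLPSZ} takes time $f(k,h)\cdot n^4$. To our knowledge the fastest algorithm so far is that of Schirrmacher et al.~\cite{SSSTV}, which takes time $f(k,h)\cdot n^3$. Nothing subcubic was known on general graphs even for $k=0$. This leads to the following question.

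\begin{mdframed}
What is the best possible dependence on $n$ in a fixed-parameter algorithm for \TMD?
\end{mdframed}

We show that it is linear.

\begin{theorem}\label{thm:main}
\TMD\ is solvable deterministically in time $f(k,h)\cdot n$, for a computable function $f$.
\end{theorem}

We obtain Theorem~\ref{thm:main} from a version in which some branch vertices have prescribed positions. A \emph{pattern} is a graph $H$ in which some vertices are declared \emph{roots}. A \emph{model} of $H$ in $G$ is a subgraph of $G$ that is a subdivision of $H$ and in which every root is represented by itself. In particular, there is no model unless all roots are vertices of $G$.

\problem{\RTMD}{$k+h$}
{A graph $G$, a set $R$ of at most $h$ vertices, a family $\F$ of patterns with at most $h$ vertices each and with roots in $R$, and an integer $k$.}
{Is there $S\subseteq V(G)\setminus R$ with $|S|\le k$ such that no member of $\F$ has a model in $G-S$?}

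\begin{theorem}\label{thm:rooted}
\RTMD\ is solvable deterministically in time $f(k,h)\cdot(n+m)$, for a computable function $f$.
\end{theorem}

Already the case $k=0$ improves the known bounds for several classical problems.

\begin{corollary}\label{cor:classical}
There is a computable function $f$ such that one can decide
\begin{enumerate}
\item[(a)] in time $f(H)\cdot n$ whether $H$ is a topological minor of $G$;
\item[(b)] in time $f(H)\cdot n$ whether $H$ is a minor of $G$;
\item[(c)] in time $f(\ell)\cdot(n+m)$ whether $\ell$ given pairs of vertices can be joined by vertex-disjoint paths.
\end{enumerate}
Moreover, every minor-closed class of graphs can be recognized in linear time.
\end{corollary}

\noindent\textbf{Remarks on Theorems~\ref{thm:main} and~\ref{thm:rooted}.}
The number of edges does not appear in Theorem~\ref{thm:main} because a dense graph can be rejected before all its edges are read. The function $f$ is enormous, and we claim no improvement in the dependence on the parameters. The algorithms answer the decision problems. They do not output $S$ or a model.

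\subsection{Related Work}

Topological minor containment was shown to be fixed-parameter tractable by Grohe, Kawarabayashi, Marx and Wollan~\cite{GKMW}, with a cubic algorithm. For \TMD\ on restricted inputs, quadratic algorithms are known on planar graphs, with parameter dependence $2^{O_h(k^2)}$~\cite{GSTplanar}, and on graphs excluding a fixed minor~\cite{GSTlogic}. On graphs of bounded genus, irrelevant vertices can be removed in linear total time~\cite{GKST}.

For minor containment and disjoint paths, the cubic bound of~\cite{RS95} was improved to quadratic by Kawarabayashi, Kobayashi and Reed~\cite{KKR}, and to $(n+m)^{1+o(1)}$ by Korhonen, Pilipczuk and Stamoulis~\cite{KPS}. The latter algorithm also finds a model. Its authors name topological minors as a possible further target, and remark that linear time seems to need other techniques. The dependence on the parameter was recently improved by Cavallaro et al.~\cite{CGKTW}.

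\subsection{Our Methods}

The algorithms of~\cite{RS95,FLPSZ,KPS} search the graph for irrelevant vertices and remove them one by one. Ours never searches for an irrelevant vertex. Irrelevant vertices occur only in the analysis, where they show that every minor-free piece of a graph is equivalent to a piece whose size is \emph{linear in its boundary}. A minor-free graph consists mostly of pieces of constant size with a comparatively tiny boundary. All these pieces can be shrunk at once by exhaustive search, so a linear-time round removes a constant fraction of the vertices. Large clique minors are handled on an unbreakable tree decomposition, which Korhonen~\cite{Kor} computes in linear time.

We borrow several ideas. Baste, Sau and Thilikos~\cite{BST} proved the linear bound on representatives for the minor relation. We extend it to topological minors with vertex deletions, following their route through treewidth and balanced separators. Comparing the folios of concentric discs, and nesting $k+1$ irrelevant regions, come from~\cite{FLPSZ}. Combing topological minor models comes from~\cite{GSTplanar,GSTcomb}. Shrinking a graph by many local replacements is classical for bounded treewidth~\cite{ACPS,BvA}, and our clustering routine is that of~\cite{CHW,LR}. The first-order definability of linkages in unbreakable graphs with a large clique minor is from~\cite{SSSTV}, and the use of high-degree vertices there follows~\cite{GKMW}. Identifying a piece by gluing it to all small representatives is from~\cite{LRSZ}.

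\paragraph{Organization of the paper.}
Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} lists the results we cite. Section~\ref{sec:statements} states the three intermediate theorems. They are proved in Sections~\ref{sec:flat}--\ref{sec:clique} and combined in Section~\ref{sec:final}. Section~\ref{sec:concl} lists open problems.

\section{Overview of the Proof}\label{sec:overview}

Call two graphs with a common boundary equivalent if no surrounding graph can tell them apart by means of small patterns and at most $k$ deletions. Call a graph irreducible if it is a smallest one in its class.

\paragraph{Small representatives.}
A large flat wall that avoids the boundary contains a vertex whose deletion preserves the class. The size required of the wall does not depend on the size $b$ of the boundary. Hence an irreducible $K_t$-minor-free graph has treewidth $O(\sqrt b)$. Parts of irreducible graphs are irreducible, and a separator recurrence then bounds the number of vertices by $O(b)$.

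\paragraph{No large clique minor.}
We find $\varepsilon n$ vertices whose removal leaves components of constant size, and pack components with equal neighborhoods into groups. For small $\varepsilon$, most vertices lie in groups too large to be irreducible. Repeated shrinking gives an equivalent graph of constant size. If a round makes too little progress, the graph has a $K_t$-minor.

\paragraph{Large clique minor.}
In an unbreakable graph with a large clique minor, the existence of a linkage depends only on small vertex sets containing its ends. If few vertices have high degree, we use first-order model checking. If many do, everything far from the roots can be replaced by a clique.

\paragraph{General graphs.}
We traverse an unbreakable tree decomposition from the leaves and replace each subtree by a small graph. A bag is unbreakable in the whole graph, but need not be unbreakable in its subtree. We therefore glue the subtree to every small graph and keep only the answers that can be certified. The representative of the true outside is always among the certified ones.

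\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $\|G\|=|V(G)|+|E(G)|$. We assume $h\ge2$ and that $\F$ lists no pattern twice. Algorithms run on a word RAM. A quantity is \emph{bounded} if it is at most a computable function of the parameters of the statement under discussion. \emph{Linear time} means a bounded multiple of the size of the input graph.

A \emph{separation} of $G$ is a pair $(A_1,A_2)$ of sets covering $V(G)$ with no edge between $A_1\setminus A_2$ and $A_2\setminus A_1$. Its \emph{order} is $|A_1\cap A_2|$. A set $X$ is \emph{$(q,p)$-unbreakable} in $G$ if every separation of order at most $p$ has a side containing at most $q$ vertices of $X$. The graph is $(q,p)$-unbreakable if $V(G)$ is. A \emph{linkage} is a union of disjoint paths, each with at least one edge.

\subsection{Minors and Models}

The \emph{branch vertices} of a model of $H$ are those that represent vertices of $H$. Every cycle of a model passes through at least three of them. This allows parts of models to be exchanged.

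\begin{observation}\label{obs:exchange}
Let $M=M_1\cup M_2$ be a model of a pattern $H$ with at most $h$ vertices, where $M_1$ and $M_2$ are edge-disjoint. Let $B$ contain $V(M_1)\cap V(M_2)$ and all roots of $H$ in $M_1$. Then $M_1$, with the vertices of $B$ added, is a model of a pattern $H_1$ with root set $B$ and at most $h$ other vertices. If $M_1'$ is a model of $H_1$ that meets $M_2$ only in $B$, then $(M_1'\cup M_2)-(B\setminus V(M))$ is a model of $H$.
\end{observation}

\begin{proof}
Suppress the vertices of $M$ that are neither branch vertices nor in $B$. No loops or parallel edges arise, so the result is a simple subdivision of $H$. Let $H_1$ be the part coming from $M_1$, together with $B$. The graph in the statement is a subdivision of the suppressed graph, and the roots of $H$ have not moved.
\end{proof}

The \emph{folio} of a graph with respect to a vertex set $B$ is the set of patterns with root set $B$ and at most $h$ other vertices that have a model in it.

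A graph has $H$ as a minor if and only if it has, as a topological minor, a member of a computable finite family depending on $H$. For $H=K_t$ the members have at most $2t^2$ vertices. To see this, take each branch set to be a minimal tree and suppress all its vertices other than attachment points and vertices of degree at least three.

A $K_t$-minor-free graph has at most $2^tn$ edges~\cite{Mader}. A graph with no subdivision of $K_s$ has $O(s^2n)$ edges~\cite{BT}.

\subsection{Flat Walls and Linkages}

A \emph{$w$-wall} is a subdivision of the elementary wall with $w$ rows and $w$ columns, as in~\cite{FLPSZ}. Its rows are disjoint, its columns are disjoint, and each row meets each column. It has treewidth at least $w$.

\begin{proposition}[\cite{DH,KK}]\label{prop:grid}
There is a computable function $c$ such that every $K_t$-minor-free graph of treewidth at least $c(t)\cdot w$ contains a $w$-wall.
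\end{proposition}

We use the Flat Wall Theorem in the form of~\cite[Section~3.2]{FLPSZ}, keeping only the conclusions we need.

\begin{proposition}[\cite{RS95,KTW}]\label{prop:flat}
Let $G$ be $K_t$-minor-free and contain a wall of size $49152t^{24}(60t^2+w)$. Then there are a set $A$ of at most $12288t^{24}$ vertices, edge-disjoint graphs $G',G''$ with $G-A=G'\cup G''$, a $w$-wall in $G''$, and a graph $\tilde G$ with $V(\tilde G)\subseteq V(G'')$ drawn in a closed disc, such that:
\begin{enumerate}
\item[(i)] the vertices of $G'\cap G''$ belong to $\tilde G$ and lie on the boundary of the disc, and every row of the wall contains a vertex of $\tilde G$;
\item[(ii)] every edge of $G''$ between two vertices of $\tilde G$ is an edge of $\tilde G$;
\item[(iii)] the neighborhood of each component of $G''-V(\tilde G)$ is a clique of $\tilde G$ with at most three vertices, and if it has three, it bounds a face in the disc.
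\end{enumerate}
\end{proposition}

A \emph{railed annulus} in a plane graph consists of disjoint nested cycles and disjoint paths, called \emph{rails}. Each rail runs from the innermost to the outermost cycle, stays in the closed annulus between them, and meets every cycle in a path. The next statement is the Linkage Combing Lemma of Golovach, Stamoulis and Thilikos, for five middle cycles and all rails. Its bound is polynomial in the unique linkage function, which is computable~\cite{KW,CGKTW}.

\begin{proposition}[\cite{GSTcomb}]\label{prop:comb}
For every $r$ there is a computable $\lambda\ge3$ with the following property. Let $G$ have a subgraph $G_0$ drawn in a closed annulus $Z$, such that all edges of $G$ with an end in the interior of $Z$ belong to $G_0$. Let $G_0$ contain a railed annulus with $\lambda$ rails and cycles $C_{-\lambda},\dots,C_\lambda$, where $C_{-\lambda}$ and $C_\lambda$ bound $Z$. Let $L$ be a linkage in $G$ with at most $r$ paths and no end in $Z$. Then there is a linkage $L'$ joining the same pairs such that $V(L')\setminus Z\subseteq V(L)$, and the part of $L'$ in the closed annulus between $C_{-2}$ and $C_2$ is contained in the rails.
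\end{proposition}

\subsection{Clique Minors, Decompositions and Logic}

A partition of a vertex set is \emph{realizable} in $G$ if $G$ has disjoint connected subgraphs, one containing each part.

\begin{proposition}[{\cite[(5.4)]{RS95}}]\label{prop:link}
Let $Y\subseteq V(G)$ and fix a model of a $K_t$-minor in $G$, with $t\ge\frac32|Y|$. Suppose no separation $(A_1,A_2)$ of order less than $|Y|$ has $Y\subseteq A_1$ and a branch set disjoint from $A_1$. Then every partition of $Y$ is realizable in $G$.
\end{proposition}

\begin{proposition}[{\cite[Section~6]{FLPSZ}}]\label{prop:cliqueirr}
There is a computable function $\tau$ with the following property. If $B\subseteq V(G)$ and $G$ has a $K_t$-minor with $t>\tau(|B|,\delta,k)$, then $G$ has a vertex $v$ such that the following holds for every $S\subseteq V(G)\setminus B$ of size at most $k$. A pattern with roots in $B$, whose edges and isolated vertices number at most $\delta$, has a model in $G-S$ if and only if it has one in $G-S-v$.
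\end{proposition}

\begin{proposition}[\cite{Kor}]\label{prop:lean}
In time $2^{O(p^2\log (p+1))}\|G\|$ one can compute a tree decomposition of $G$ in which adjacent bags share at most $p$ vertices and every bag is $(p,p)$-unbreakable in $G$.
\end{proposition}

\begin{proposition}[\cite{Seese,FG}]\label{prop:fo}
A first-order sentence $\varphi$ can be evaluated on a vertex-colored graph of maximum degree $d$ in time $f(\varphi,d)\cdot n$, for a computable function $f$.
\end{proposition}

\section{Statements of Main Theorems}\label{sec:statements}

\subsection{Boundaried Graphs and Equivalence}

A \emph{boundaried graph} is a pair $(P,B)$ with $B\subseteq V(P)$. The vertices outside $B$ are \emph{interior}. Interior vertices may be renamed freely, so that a graph glued to $P$ meets it only in $B$. Boundaries of equal size are compared through a bijection.

\begin{definition}[Tests]
A \emph{test} on $B$ is a triple $(F,D,H)$, where $F$ is a graph with $B\subseteq V(F)$, $D\subseteq B$, and $H$ is a pattern with at most $h$ vertices whose roots lie in $F$. The graph $P$ \emph{passes} the test if $H$ has a model in $(P\cup F)-D$. We write $P\sim P'$ if $P$ and $P'$ pass the same tests.
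\end{definition}

\begin{definition}[Equivalence]
The \emph{signature} of $(P,B)$ is the set of pairs $(j,\gamma)$, where $j\le k$ and $\gamma$ is the $\sim$-class of $P-S$ for some set $S$ of at most $j$ interior vertices. Graphs with the same signature are \emph{$(k,h)$-equivalent}, written $P\equiv P'$. A boundaried graph is \emph{irreducible} if no equivalent one has fewer vertices.
\end{definition}

Equivalence implies $P\sim P'$, and it implies equivalence for all smaller values of $h$. If $(G,R)\equiv(G',R)$, then $G$ and $G'$ give the same answer to \RTMD; this is seen from the tests with $F$ the edgeless graph on $R$.

An interior vertex $v$ is \emph{irrelevant} if $P-S\sim P-S-v$ for every set $S$ of at most $k$ interior vertices. In that case $P\equiv P-v$, so $P$ is reducible.

\begin{lemma}\label{lem:finite}
The relation $\equiv$ is decidable, and its number of classes is bounded in terms of $|B|$, $k$ and $h$.
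\end{lemma}

\begin{proof}
Call a test small if $F$ has at most $h$ vertices outside $B$. There are boundedly many small tests up to renaming, so it suffices to show that they determine $\sim$.

Suppose $P$ and $P'$ pass the same small tests, and $P$ passes $(F,D,H)$ with a model $M$. In $M\cap F$, suppress the vertices that are neither in $B$ nor branch vertices, and add the missing vertices of $B$. Call the result $F'$. By Observation~\ref{obs:exchange}, $P$ passes the small test $(F',D,H)$. So $P'$ passes it too. Expanding the edges of $F'$ back into paths of $F$ shows that $P'$ passes $(F,D,H)$.
\end{proof}

\begin{lemma}[Replacement]\label{lem:replace}
Let $G=P\cup Q$, $C=V(P)\cap V(Q)$ and $B\subseteq V(Q)$. If $(P,C)\equiv(P',C)$, then $(G,B)\equiv(P'\cup Q,B)$. In particular, if $(G,B)$ is irreducible, then so is $(P,C)$.
\end{lemma}

\begin{proof}
Let $S\subseteq V(G)\setminus B$ have size at most $k$. Put $S_0=S\cap V(Q)$ and $S_1=S\setminus S_0$. Choose an interior set $S_1'$ of $P'$ with $|S_1'|\le|S_1|$ and $P-S_1\sim P'-S_1'$. We claim that $G-S\sim(P'\cup Q)-(S_0\cup S_1')$.

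Take a test $(F,D,H)$ on $B$. If $D$ contains a root of $H$, both graphs fail it. Otherwise put $E=S_0\cup D$. The two graphs pass it exactly when $P-S_1$ and $P'-S_1'$, respectively, pass the test $((Q\cup F)-(E\setminus C),\,E\cap C,\,H)$ on $C$. This proves the claim, and the lemma follows by symmetry.
\end{proof}

\subsection{Main Theorems}

\begin{theorem}[Small representatives]\label{thm:rep}
There are computable functions $\alpha$ and $\rho$ such that every irreducible boundaried graph $(P,B)$ satisfies the following.
\begin{enumerate}
\item[(a)] If $P$ is $K_t$-minor-free, then $|V(P)|\le\alpha(t,k,h)\cdot(|B|+1)$.
\item[(b)] In all cases, $|V(P)|\le\rho(|B|,k,h)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Compression]\label{thm:compress}
Let $h\ge2t^2$. Given $(G,B)$, one can in time $f(t,k,h,|B|)\cdot\|G\|$ either report correctly that $G$ has a $K_t$-minor, or compute an equivalent boundaried graph of bounded size. The function $f$ is computable.
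\end{theorem}

\begin{theorem}[Unbreakable graphs]\label{thm:unbr}
Let $p=k+6h^2$ and $q\ge p$. On $(q,p)$-unbreakable graphs, \RTMD\ is solvable in time $f(k,h,q)\cdot\|G\|$, for a computable function $f$.
\end{theorem}

Theorem~\ref{thm:rooted} is deduced from these in Section~\ref{sec:final}. It implies the other results of the introduction as follows.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:classical}]
We may assume $\F\ne\emptyset$. If $G$ contains a subdivision of $K_{k+h}$, then a subdivision of $K_h$ survives any $k$ deletions, and the answer is negative. So we reject as soon as the number of edges read exceeds the $O((k+h)^2n)$ bound of~\cite{BT}. Otherwise we apply Theorem~\ref{thm:rooted} with $R=\emptyset$.

Parts (a) and (b) of the corollary are cases of Theorem~\ref{thm:main} with $k=0$. For (c), apply Theorem~\ref{thm:rooted} with $k=0$ to the pattern whose vertices are the terminals, all of them roots, and whose edges are the given pairs. The last statement follows from (b) and the Graph Minor Theorem~\cite{RS04}.
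\end{proof}

\section{Irrelevant Vertex in a Large Flat Wall}\label{sec:flat}

In this section we find a vertex that is irrelevant in every surrounding graph, using a wall whose size does not depend on the boundary. We first turn a flat wall into a plane graph.

\begin{definition}[Chart]
A \emph{chart} of a graph $G$ is a plane graph $\Gamma$ with disjoint nonempty sets $V_x\subseteq V(G)$, $x\in V(\Gamma)$. Each $x$ is either a \emph{node}, in which case $V_x=\{x\}$, or a \emph{flap}. We require:
\begin{enumerate}
\item[(C1)] a flap $x$ has at most three neighbors in $\Gamma$, all of them nodes, and each component of $G[V_x]$ has neighborhood exactly $N_\Gamma(x)$ in $G$;
\item[(C2)] nodes adjacent in $\Gamma$ are adjacent in $G$;
\item[(C3)] if a node $x$ is not on the outer face, then each neighbor of $x$ in $G$ lies in $V_y$ for some $y\in N_\Gamma(x)$.
\end{enumerate}
For a region $Z$ of the plane, $V(Z)$ is the union of the sets $V_x$ with $x\in Z$.
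\end{definition}

A path of $\Gamma$ \emph{lifts} to a path of $G$: replace each flap $x$ on it by a path inside $V_x$. Disjoint paths lift to disjoint paths.

\begin{lemma}\label{lem:chart}
There are $a$ and $c_1$, computable from $t$, such that the following holds for all $w\ge1$. Every $K_t$-minor-free graph $G$ of treewidth at least $c_1w$ has a set $A$ of at most $a$ vertices such that $G-A$ has a chart of treewidth at least $w$.
\end{lemma}

\begin{proof}
Apply Propositions~\ref{prop:grid} and~\ref{prop:flat} to get a $(3w+3)$-wall in $G''$. The nodes of $\Gamma$ are the vertices of $\tilde G$, joined by the edges of $G''$ between them. For each nonempty set $N$ that is the neighborhood of a component of $G''-V(\tilde G)$, add one flap $x$ adjacent to $N$. Let $V_x$ be the union of all components with neighborhood $N$.

Draw $x$ in the face bounded by $N$ if $|N|=3$, and close to the corresponding edge or vertex of $\tilde G$ if $|N|\le2$. The drawing stays in the disc, so the vertices of $G'\cap G''$ are on its outer face. Hence $\Gamma$ is a chart.

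A \emph{cross} is the union of a row and a column of the wall. Identifying each $V_x$ to $x$ maps the crosses to connected, pairwise intersecting subgraphs of $\Gamma$, that is, to a bramble. Let $Y$ meet all of them. Every cross is connected and contains a node, so a cross meeting $V_x$ for a flap $x$ contains a neighbor of $x$. Replacing the flaps in $Y$ by their neighbors therefore gives at most $3|Y|$ vertices of $G$ that meet every cross. They meet all rows or all columns, so $|Y|\ge w+1$. Thus $\tw(\Gamma)\ge w$.
\end{proof}

Let $(P,B)$ be a boundaried graph and let $\Gamma$ be a chart of $P-A$. A closed disc $\Delta$ bounded by a cycle of $\Gamma$ is \emph{clean} if it contains no vertex of the outer face of $\Gamma$ and $V(\Delta)\cap B=\emptyset$. We write $\tw(\Delta)$ for the treewidth of the part of $\Gamma$ in $\Delta$.

We will take large walls inside plane graphs by Proposition~\ref{prop:grid}. After passing to a subwall of proportional size, we may always assume that the perimeter bounds the outer face of the wall.

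\begin{lemma}\label{lem:disc}
There is a computable function $g$ with the following property. Let $|A|\le a$ and let $\Delta$ be a clean disc with $\tw(\Delta)\ge g(a,h,w)$. Then there is a clean disc $\Delta'\subseteq\Delta$ with $\tw(\Delta')\ge w$ such that, for every test $(F,D,H)$ and every model $M$ of $H$ in $P\cup F$, there is a model $M'$ of $H$ in $P\cup F$ with
\[V(M')\subseteq\bigl(V(M)\cup V(\Delta)\bigr)\setminus V(\Delta').\]
\end{lemma}

\begin{proof}
Let $r=(h+a)(h+1)$, and take $\lambda$ from Proposition~\ref{prop:comb}. Let $\sigma$ bound the number of possible folios with respect to a set of at most $a+\lambda$ vertices.

\medskip\noindent\textbf{Choice of $\Delta'$.}
For large enough $g$, the disc $\Delta$ contains a railed annulus with rails $Q_1,\dots,Q_\lambda$ and $(\sigma(r+1)+1)(2\lambda+1)$ cycles, with one further property. Strictly between any two consecutive cycles there is a disc of treewidth at least $w$ that is bounded by a cycle of $\Gamma$ and avoids the rails. To obtain this, take a large wall. Use well-spaced concentric layers as cycles, the left parts of $\lambda$ middle rows as rails, and $w$-subwalls on the right side for the discs. Fix a lift $\hat Q_i$ of each rail.

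Split the cycles, from the inside out, into \emph{blocks} of $2\lambda+1$ consecutive cycles. For block $j$, let $Z_j$ be the closed annulus it spans, and let $\Theta_j$ be the closed disc bounded by its middle cycle. The path $\hat Q_i$ has exactly one edge $e_{ij}$ with exactly one end in $V(\Theta_j)$. Let $u_{ij}$ be the other end.

Let $I_j$ be the graph on $V(\Theta_j)\cup B_j$, where $B_j=A\cup\{u_{1j},\dots,u_{\lambda j}\}$. Its edges are $e_{1j},\dots,e_{\lambda j}$ and the edges of $P$ with one end in $V(\Theta_j)$ and the other in $V(\Theta_j)\cup A$. Identify $B_j$ with $B_{j'}$ by fixing $A$ and matching $u_{ij}$ with $u_{ij'}$. By the pigeonhole principle there are blocks $j_0<j_1<\dots<j_{r+1}$ whose graphs $I_j$ have the same folio with respect to $B_j$.

Let $\Delta'$ be the disc provided between block $j_0$ and the next block. This choice does not depend on the test.

\medskip\noindent\textbf{Combing the model.}
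Let $M$ be a model of $H$ in $G=P\cup F$. Let $T_0$ consist of the branch vertices and $V(M)\cap A$, and let $T=N_M[T_0]$. Then $|T|\le r$. The components of $M-T_0$ that have an edge form a linkage $L$ with all ends in $T$. Choose $j\in\{j_1,\dots,j_{r+1}\}$ with $V(Z_j)\cap T=\emptyset$.

Delete $A$ and $V(M)\setminus V(L)$ from $G$. The latter set lies in $T$, so it avoids $V(Z_j)$. Then identify $V_x$ to $x$ for each flap $x\in Z_j$, and call the result $G^\circ$. Since $\Delta$ is clean, (C1)--(C3) show that $G^\circ$ satisfies the hypothesis of Proposition~\ref{prop:comb}, with $G_0$ the part of $\Gamma$ in $Z_j$.

A path of $L$ that enters $V_x$, for a flap $x\in Z_j$, contains two of the at most three neighbors of $x$. So at most one path enters $V_x$, and the image of $L$ in $G^\circ$ contains a linkage joining the same pairs. Comb this linkage by Proposition~\ref{prop:comb} and lift the result to $G$. Whenever it passes through a flap by two edges of a rail $Q_i$, lift it along $\hat Q_i$. Substituting the lifted linkage for $L$ gives a model $\hat M$ of $H$ with $V(\hat M)\subseteq V(M)\cup V(Z_j)$.

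Consider an edge $e$ of $\hat M-A$ with exactly one end in $V(\Theta_j)$. It corresponds to an edge of $\Gamma$ that leaves the middle cycle $C_0$ of block $j$ outwards. Its ends lie in $V(Z_j)$ and so not in $T$; hence $e$ belongs to the lifted linkage. The edge of $\Gamma$, and all edges adjacent to it, lie between $C_{-2}$ and $C_2$. There the combed linkage follows the rails. By our choice of lifts, $e=e_{ij}$ for some $i$.

\medskip\noindent\textbf{Moving the inner part.}
Let $M_1$ consist of the vertices of $\hat M$ in $V(\Theta_j)$ and the edges of $\hat M$ incident with them. Let $M_2=\hat M-V(\Theta_j)$. We have just shown that $M_1\subseteq I_j$. No root of $H$ lies in $V(\Theta_j)$, because $\Delta$ is clean.

Observation~\ref{obs:exchange}, applied with the set $B_j$, gives a pattern $H_1$ in the folio of $I_j$. Each $u_{ij}$ has degree at most one in $H_1$. The same pattern has a model in $I_{j_0}$. In that model, prolong the path ending at $u_{ij_0}$ along $\hat Q_i$ up to $u_{ij}$. If there is no such path, just replace the isolated vertex $u_{ij_0}$ by $u_{ij}$.

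We obtain a model $M_1'$ of $H_1$ rooted at $B_j$. Its other vertices lie in $V(\Theta_j)$, and each of them lies in $V(\Theta_{j_0})$ or on a lifted rail. Observation~\ref{obs:exchange} combines $M_1'$ and $M_2$ into a model $M'$ of $H$ with $V(M')\subseteq V(M)\cup V(\Delta)$. Finally, $\Delta'$ lies in $\Theta_j\setminus\Theta_{j_0}$ and avoids the rails, so $M'$ avoids $V(\Delta')$.
\end{proof}

\begin{lemma}\label{lem:tw}
There is an integer $c$, computable from $t$, $k$ and $h$, such that every irreducible $K_t$-minor-free $(P,B)$ satisfies $\tw(P)+1\le c\sqrt{\max(|B|,1)}$.
\end{lemma}

\begin{proof}
Take $a$ from Lemma~\ref{lem:chart}. Put $w_{k+1}=1$ and $w_i=g(a,h,w_{i+1})$ for $i=k,\dots,0$. Suppose the inequality fails for a large enough $c$. By Lemma~\ref{lem:chart} and Proposition~\ref{prop:grid}, there is a chart of $P-A$ with a wall so large that $|B|+1$ disjoint $w_0$-subwalls fit strictly inside its perimeter. The discs they bound are disjoint, so one of them, say $\Delta_0$, is clean.

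Repeated use of Lemma~\ref{lem:disc} gives clean discs $\Delta_0\supseteq\Delta_1\supseteq\dots\supseteq\Delta_{k+1}$ with $\tw(\Delta_i)\ge w_i$. Pick $v\in V(\Delta_{k+1})$. We show that $v$ is irrelevant, which is a contradiction.

Let $S$ be a set of at most $k$ interior vertices. For some $i\le k$, it avoids $V(\Delta_i)\setminus V(\Delta_{i+1})$. Suppose $P-S$ passes a test $(F,D,H)$ with a model $M$. Lemma~\ref{lem:disc} gives a model within $(V(M)\cup V(\Delta_i))\setminus V(\Delta_{i+1})$. This set avoids $S$, $D$ and $v$. So $P-S-v$ passes the test too. The converse is trivial.
\end{proof}

\section{Small Representatives: Proof of Theorem~\ref{thm:rep}}\label{sec:rep}

\begin{lemma}\label{lem:pump}
An irreducible $K_t$-minor-free $(P,B)$ has size bounded in terms of $t$, $k$, $h$ and $|B|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tw}, $P$ has a rooted binary tree decomposition whose bags contain $B$ and have size at most a bounded $\omega$. For a node $u$, let $P_u$ be the subgraph induced by the bags at and below $u$, with the bag of $u$ as its boundary. Each $P_u$ is irreducible by Lemma~\ref{lem:replace}.

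Irreducible graphs of different sizes are inequivalent. So, by Lemma~\ref{lem:finite}, the number $x_u=|V(P_u)|+\omega$ takes at most a bounded number $\sigma$ of values. Walk down from the root, always moving to a child with the largest $x_u$. The value never increases, and at each step it falls by a factor of at most two. At a leaf it is at most $2\omega$. Hence $|V(P)|\le2^\sigma\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
(a) Take $c$ from Lemma~\ref{lem:tw} and put $b_0=3(28c)^2$. Let $\alpha$ be the bound of Lemma~\ref{lem:pump} for boundaries of size at most $b_0$. Writing $b=|B|$, it suffices to show that
\[|V(P)|\le\alpha\,(b-14c\sqrt b)\qquad\text{whenever } b\ge b_0/3.\]
For $b_0/3\le b\le b_0$ this holds because $b-14c\sqrt b\ge b/2\ge1$.

Let $b>b_0$, and use induction. By Lemma~\ref{lem:tw}, $P$ has a separation $(A_1,A_2)$ of order at most $c\sqrt b$ with $|B\setminus A_i|\le2b/3$ for $i=1,2$. Give $P[A_i]$ the boundary $(B\cap A_i)\cup(A_1\cap A_2)$, of size $b_i$. Both graphs are $K_t$-minor-free, and both are irreducible by Lemma~\ref{lem:replace}. Moreover,
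\[b/3\le b_i\le 2b/3+c\sqrt b<b\qquad\text{and}\qquad b_1+b_2\le b+2c\sqrt b.\]
Since $28/\sqrt3>16$, induction gives
\[|V(P)|\le\alpha\bigl(b+2c\sqrt b-28c\sqrt{b/3}\bigr)\le\alpha\,(b-14c\sqrt b).\]

(b) Put $\delta=(|B|+h)^2$ and $t=\tau(|B|,\delta,k)+1$. Suppose $P$ has a $K_t$-minor, and take $v$ from Proposition~\ref{prop:cliqueirr}. The edgeless pattern on $B$ shows that $v\notin B$. For every interior set $S$ of size at most $k$, the graphs $P-S$ and $P-S-v$ have the same folio with respect to $B$. By Observation~\ref{obs:exchange} they pass the same tests. So $v$ is irrelevant, a contradiction. Hence $P$ is $K_t$-minor-free, and (a) applies.
\end{proof}

\section{Graphs with No Large Clique Minor: Proof of Theorem~\ref{thm:compress}}\label{sec:compress}

Let $d=2^t$. Every minor of a $K_t$-minor-free graph has at most $d$ times as many edges as vertices, and so is $2d$-degenerate. The first two lemmas are standard; we include proofs for completeness.

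\begin{lemma}\label{lem:cluster}
Given $\varepsilon>0$ and $G$, one can compute in time $f(t,\varepsilon)\cdot\|G\|$ a set $X$ such that every component $K$ of $G-X$ has $|N[K]|\le s$. Here $f$ and $s=s(t,\varepsilon)$ are computable. If $G$ is $K_t$-minor-free, then $|X|\le\varepsilon n$.
\end{lemma}

\begin{proof}
Let $X_0$ be the set of vertices of degree greater than $d'=4d/\varepsilon$. We maintain a partition of $G-X_0$ into connected clusters, starting from single vertices. In the quotient graph, the weight of an edge is the number of edges it represents.

In one iteration, every non-isolated cluster selects its heaviest incident edge, with ties broken by a fixed order. The selected edges form a forest. Splitting them by parity of depth gives two star forests, and we contract the heavier one. An iteration takes linear time. If clusters had size at most $z$ before it, they have size at most $z(1+zd')$ after it.

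Suppose $G$ is $K_t$-minor-free. Then the quotient has an orientation with out-degrees at most $2d$. If its total weight is $y$, the selected weights sum to at least $y/(2d)$. An edge is selected at most twice, so the contracted star forest has weight at least $y/(8d)$. Initially $y\le dn$. After a number of iterations depending only on $t$ and $\varepsilon$, at most $\varepsilon n/4$ edges join different clusters. Also $|X_0|\le\varepsilon n/2$.

On any input, we run this number of iterations. We return $X_0$ together with the ends of all edges between clusters.
\end{proof}

\begin{lemma}\label{lem:nbhd}
Let $G$ be $K_t$-minor-free, let $X\subseteq V(G)$, and let $\mathcal N$ be the set of distinct neighborhoods of components of $G-X$. Then $\sum_{N\in\mathcal N}(|N|+1)\le\nu\,(|X|+1)$, where $\nu=(d+1)(d+4^d+1)$.
\end{lemma}

\begin{proof}
Choose one component for each $N\in\mathcal N$. Start from the edgeless graph on $X$ and go through the sets $N$. If $N$ contains two vertices that are not yet adjacent, join one such pair. The final graph is a minor of $G$, so at most $d|X|$ sets contribute an edge. The other sets are cliques of this $2d$-degenerate graph, so there are at most $4^d|X|+1$ of them. Thus $|\mathcal N|\le(d+4^d)|X|+1$.

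Contracting each chosen component to a vertex shows that $\sum|N|\le d(|X|+|\mathcal N|)$. The two bounds give the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Let $\alpha=\alpha(t,k,h)\ge1$, $\varepsilon=1/(8\alpha\nu)$, $s=s(t,\varepsilon)$ and $s'=\alpha(s+1)+s$. While the current graph $G$ has $n>(|B|+1)/\varepsilon$ vertices, perform the following round.
\begin{enumerate}
\item If $G$ has more than $dn$ edges, report a $K_t$-minor.
\item Compute $X$ by Lemma~\ref{lem:cluster} and add $B$ to it. Sort the components of $G-X$ by their neighborhoods.
\item For each neighborhood $N$, pack the components with neighborhood $N$ greedily into \emph{groups}. Close a group as soon as it has more than $\alpha(|N|+1)$ vertices. At most $\alpha(|N|+1)$ vertices are left over for this $N$, and each group has at most $s'$ vertices.
\item For each group $U$, let $P_U$ be the graph on $N[U]$ formed by the edges with an end in $U$, with boundary $N(U)$. Search exhaustively for an equivalent graph with fewer vertices. If there is one, substitute it for $P_U$.
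\item Remove duplicate edges. If fewer than $n/(2s')$ groups were replaced, report a $K_t$-minor.
\end{enumerate}

\noindent\textbf{Correctness.}
Distinct groups are disjoint and nonadjacent, so one substitution does not affect the other graphs $P_U$. By Lemma~\ref{lem:replace}, the current graph is always equivalent to the input. Since $h\ge2t^2$, it has a $K_t$-minor exactly when the input does.

It remains to check that nothing is reported when $G$ is $K_t$-minor-free. Step~1 reports nothing. In Step~2 we have $|X|+1\le2\varepsilon n$. By Lemma~\ref{lem:nbhd}, the number of vertices outside all groups is at most
\[|X|+\alpha\nu(|X|+1)\le4\alpha\nu\varepsilon n=n/2.\]
So there are at least $n/(2s')$ groups. Each $P_U$ is $K_t$-minor-free and has more than $\alpha(|N(U)|+1)$ vertices. By Theorem~\ref{thm:rep}(a) it is reducible, and so it is replaced.

\medskip\noindent\textbf{Running time.}
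Each $P_U$ has bounded size, and can be read from the adjacency lists of $U$. By Lemma~\ref{lem:finite}, the search in Step~4 takes bounded time per group. Neighborhoods and edges are tuples of bounded length, so radix sort handles them in linear time. After Step~1, a round therefore takes time $O(n)$ with a bounded constant. Each completed round multiplies $n$ by at most $1-1/(2s')$. The total time is linear.
\end{proof}

\section{Graphs with Large Clique Minor: Proof of Theorem~\ref{thm:unbr}}\label{sec:clique}

Let $(G,R,\F,k)$ be an instance in which $G$ is $(q,p)$-unbreakable, with $p=k+6h^2\le q$. Apply Theorem~\ref{thm:compress} to $(G,R)$ with $t=4q$ and with $\max(h,2t^2)$ in place of $h$. If it returns a graph, we solve the problem there by exhaustive search. For the rest of the section we assume that $G$ has a $K_{4q}$-minor.

A vertex is \emph{heavy} if its degree in $G$ is at least $3q$, and \emph{light} otherwise. Given a graph and a vertex set $U$, let $\partial U$ be the set of vertices of $U$ with a neighbor outside $U$. The set $U$ is \emph{small} if $|U|\le q$. A small set is \emph{tight} if no small superset $U'$ has $|\partial U'|<|\partial U|$.

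\begin{lemma}\label{lem:linking}
Let $S,W\subseteq V(G)$ be disjoint, with all vertices of $W$ heavy. Let $U$ be tight in $G_1=G-S-W$, and suppose $|S|+(h+1)|W|+|\partial U|\le p$, where $\partial$ refers to $G_1$. Form $G_2$ from $G_1-(U\setminus\partial U)$ by adding $h$ copies of each $w\in W$, each adjacent to the neighbors of $w$ in $G_1-U$. Let $Y'$ be the set of copies. Then every partition of $Y=\partial U\cup Y'$ is realizable in $G_2$.
\end{lemma}

\begin{proof}
At least $2q\ge\frac32|Y|$ branch sets of the clique minor avoid $S\cup W\cup U$. We apply Proposition~\ref{prop:link} to them in $G_2$. Suppose a separation $(A_1,A_2)$ of order less than $|Y|$ has $Y\subseteq A_1$ and a branch set disjoint from $A_1$. Then $A_2$ meets all these branch sets, so $|A_2\setminus Y'|>q$.

Put $U'=U\cup(A_1\setminus Y')$. The pair $(U',A_2\setminus Y')$ is a separation of $G_1$ with separator $(A_1\cap A_2)\setminus Y'$. Adding $S\cup W$ to both sides gives a separation of $G$ of order at most $p$. By unbreakability, $U'$ is small.

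Each copy has more than $q$ neighbors in $G_2$, none of them a copy. They do not all fit in $U'$, so the copy lies in $A_2$. Hence $Y'\subseteq A_1\cap A_2$, and $|\partial U'|<|Y|-|Y'|=|\partial U|$. This contradicts tightness.
\end{proof}

\subsection{Few Heavy Vertices}

\begin{lemma}\label{lem:few}
If $G$ has at most $\eta$ heavy vertices, the instance can be solved in time $f(k,h,q,\eta)\cdot\|G\|$, for a computable function $f$.
\end{lemma}

\begin{proof}
Let $G\langle U\rangle$ be $G[U]$ with $\partial U$ made into a clique. We first claim that a partition of a set $Z$ with $|Z|\le p$ is realizable in $G$ if and only if it is realizable in $G\langle U\rangle$ for every small $U\supseteq Z$.

For the forward direction, intersect the connected subgraphs with $U$. If one of them leaves $U$, then each component of its intersection with $U$ meets $\partial U$. So the intersections are connected in $G\langle U\rangle$.

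For the converse, choose a small $U\supseteq Z$ with $|\partial U|$ minimum. It is tight, and $|\partial U|\le|Z|\le p$. Take a realization $T_1,\dots,T_s$ in $G\langle U\rangle$. Partition $\partial U$ into the nonempty sets $V(T_i)\cap\partial U$ and singletons. By Lemma~\ref{lem:linking} with $S=W=\emptyset$, this partition is realizable in $G-(U\setminus\partial U)$. The resulting subgraphs replace the added clique edges. This proves the claim.

By the claim, realizability of a partition of at most $p$ vertices is expressed in $G$ by a first-order formula computable from $p$ and $q$. Now $H$ has a model in $G-S$ exactly when the following choices can be made, with all chosen vertices distinct and outside $S$.
\begin{itemize}
\item Choose the branch vertices, with the roots in place.
\item For each edge of $H$, with branch vertices $x$ and $y$, choose the edge $xy$, or a common neighbor of $x$ and $y$, or a pair consisting of a neighbor of $x$ and a neighbor of $y$.
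\item Require that the partition of $S$ and the chosen vertices, into these pairs and singletons, is realizable in $G$.
\end{itemize}
This involves at most $k+h^2\le p$ vertices. Quantifying over the elements of $S$ gives a first-order sentence that holds exactly when the answer is positive. The roots are marked by colors.

For each heavy vertex $w$, introduce one color for $w$ and one for $N(w)$, and then delete the edges at $w$. Adjacency in $G$ is definable in the resulting graph, whose degrees are below $3q$. Proposition~\ref{prop:fo} finishes the proof.
\end{proof}

\subsection{Many Heavy Vertices}

Put $L_0=R$, and let $L_{i+1}$ consist of $L_i$ and the neighbors of its light vertices. Let $\ell=(h+1)(q+1)$ and $L=L_\ell$. The size of $L$ is bounded. Let $G^*$ be $G[L]$ together with a clique $\Omega$ of $k+h^2$ new vertices, each adjacent to all of $\partial L$. A light vertex of $L_{\ell-1}$ has the same neighbors in $G^*$ as in $G$.

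\begin{lemma}\label{lem:many}
If at least $k+h$ heavy vertices lie outside $L$, then $G$ and $G^*$ give the same answer.
\end{lemma}

\begin{proof}
Let $H\in\F$, and let $S\subseteq V(G)\setminus R$ and $S'\subseteq\Omega$ have size at most $k$ each. We prove two statements.
\begin{enumerate}
\item[(a)] If $H$ has a model in $G-S$, then it has one in $G^*-(S\cap L)-S'$.
\item[(b)] If $H$ has a model in $G^*-(S\cap L)$, then it has one in $G-S$.
\end{enumerate}
Together they show that intersecting a solution for either graph with $L$ gives a solution for the other.

For (a), move each branch vertex outside $L$ to its own vertex of $\Omega\setminus S'$. For each path of the model that represents an edge and is not contained in $L$, keep its maximal initial and final segments in $L$. Reconnect it through its own vertex of $\Omega\setminus S'$. At most $h^2$ vertices of $\Omega$ are used.

For (b), let $M$ be a model in $G^*-(S\cap L)$. Let $W_1$ be the set of heavy branch vertices of $M$ in $L$. Let $W_2$ be a set of $h$ heavy vertices outside $L\cup S$. Put $W=W_1\cup W_2$ and $G_1=G-S-W$. From now on $\partial$ refers to $G_1$.

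\medskip\noindent\textbf{Tight sets stay close.}
For a small set $Z\subseteq V(G_1)\cap L_i$, let $U(Z)$ be a small superset of $Z$ in $G_1$ that minimizes first $|\partial U|$ and then $|U|$. It is tight, and $|\partial U(Z)|\le|Z|$. We claim that $U(Z)\subseteq L_{i+q}$.

Write $U=U(Z)$. The vertices of $U\setminus\partial U$ have degree less than $q+p$ in $G$, so they are light. Let $U_0$ be the union of the components of $G_1[U\setminus\partial U]$ that meet $Z$. Then $U'=Z\cup N_{G_1}[U_0]$ satisfies $U'\subseteq U$ and $\partial U'\subseteq\partial U$. By minimality $U'=U$, and the claim follows.

\medskip\noindent\textbf{Closing under branch vertices.}
Start with $T=\emptyset$. Put $Z=(R\cup N_M[T])\setminus W_1$ and $U=U(Z)$. If $U$ contains a branch vertex outside $T$, add it to $T$ and repeat.

We check by induction that $Z\subseteq V(G_1)\cap L_{j(q+1)}$ when $|T|=j\le h$. Given this, $U\subseteq L_{j(q+1)+q}\subseteq L_{\ell-1}$. A branch vertex in $U$ is not in $W_1$, so it is light. Its neighbors in $M$ therefore lie in $L_{(j+1)(q+1)}$, and they avoid $S\cup W_2$. This completes the induction.

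The process stops after at most $h$ additions. We then have a tight set $U\subseteq L_{\ell-1}$ with $R\subseteq U\cup W_1$ and $|\partial U|\le h+h^2$. Every branch vertex in $U$ has all its $M$-neighbors in $U\cup W_1$. Lemma~\ref{lem:linking} applies, since $k+2h(h+1)+h+h^2\le p$.

\medskip\noindent\textbf{Rerouting.}
Let $M_0$ consist of the branch vertices in $U\cup W_1$ and the edges of $M$ with both ends in $U\cup W_1$. It is a subgraph of $G-S$. The other edges of $M$ split into \emph{outer paths}, whose ends are branch vertices or vertices of $M_0$, and whose inner vertices are neither. No outer path is closed and no two have the same ends, because every cycle of $M$ has three branch vertices. For the same reason, no edge of $M_0$ joins the ends of an outer path.

Suppose an outer path has an end $u\in U$. Then $u$ has an $M$-neighbor outside $U\cup W_1$. So $u$ is not a branch vertex, and it is an end of just this one outer path. Moreover $u\in\partial U$. If $u$ is heavy, this follows from its degree. If $u$ is light, that $M$-neighbor is a neighbor of $u$ in $G_1-U$.

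The branch vertices outside $U\cup W_1$ are not roots, so we may move them to distinct vertices of $W_2$. Every end of an outer path now lies in $\partial U$ or in $W$. A vertex of $W$ is an end of fewer than $h$ outer paths, and we assign a different copy of it to each of them. The ends of the outer paths become disjoint pairs in the set $Y$ of Lemma~\ref{lem:linking}. Complete these pairs to a partition with singletons.

The lemma gives disjoint paths joining the pairs, with all inner vertices in $G_1-U$. Replace the copies by their originals and add $M_0$ and the moved branch vertices. The result is a model of $H$ in $G-S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbr}]
Compute $L$ and the heavy vertices. If at least $k+h$ of them lie outside $L$, solve the problem on the bounded-size graph $G^*$, by Lemma~\ref{lem:many}. Otherwise apply Lemma~\ref{lem:few} with $\eta=|L|+k+h$.
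\end{proof}

\section{Final Argument: Proof of Theorem~\ref{thm:rooted}}\label{sec:final}

Throughout, $p=k+6h^2$. We first extend Theorem~\ref{thm:unbr} to graphs with an unbreakable core, and remove the need for a promise.

\begin{lemma}\label{lem:twins}
Let $(G,R,\F,k)$ be an instance, and let $X\supseteq R$ be such that $|N[K]|\le c$ for every component $K$ of $G-X$. In time $f(k,h,c)\cdot\|G\|$ one can compute an induced subgraph $G'$ that contains $X$ and gives the same answer. If $X$ is $(c,p)$-unbreakable in $G$, then $G'$ is $(q,p)$-unbreakable. Here $f$ and $q=q(k,h,c)\ge p$ are computable.
\end{lemma}

\begin{proof}
Two components have the same \emph{type} if some automorphism of $G$ swaps them and fixes all other vertices. A type is described by a neighborhood and a code of bounded length, so we can sort the components by type in linear time. Keep $\mu=k+h+c^2+p$ components of each type, or all of them if there are fewer. Delete the rest to obtain $G'$.

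A solution for $G$ restricts to one for $G'$. Conversely, let $S$ be a solution for $G'$, and suppose $M$ is a model of some $H\in\F$ in $G-S$. Fix a type, with neighborhood $N$. A component of this type that meets $M$ contains a branch vertex, or contains the interior of a subpath of $M$ with both ends in $N$. Two components without branch vertices cannot give subpaths with the same ends. So $M$ meets at most $h+c^2$ components of the type. If some components of the type were deleted, an automorphism moves the ones met by $M$ to kept components that avoid $S$. Doing this for all types gives a model in $G'-S$, a contradiction.

Now let $X$ be $(c,p)$-unbreakable in $G$, and let $(A_1,A_2)$ be a separation of $G'$ of order at most $p$. Each deleted component has the type of a kept component that avoids $A_1\cap A_2$. Putting it on the same side as that component extends the separation to $G$. Hence, say, $|A_1\cap X|\le c$.

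At most $p$ components meet $A_1\cap A_2$. Any other component meeting $A_1$ has its neighborhood in $A_1\cap X$. There are boundedly many such types, with at most $\mu$ components each. So $|A_1|$ is bounded.
\end{proof}

\begin{lemma}\label{lem:partial}
Given an instance and a set $X$ as in Lemma~\ref{lem:twins}, one can in linear time either return the correct answer or return ``unknown''. The second outcome does not occur if $X$ is $(c,p)$-unbreakable.
\end{lemma}

\begin{proof}
Compute $G'$ and $q$ by Lemma~\ref{lem:twins}, and decompose $G'$ by Proposition~\ref{prop:lean}. Each tree edge defines a separation of order at most $p$, and the sizes of all sides can be computed in linear time. Look for a node $z$ such that, for each tree edge at $z$, the side away from $z$ has at most $q$ vertices. If there is none, return ``unknown''.

If $X$ is $(c,p)$-unbreakable, such a node exists. Indeed, $G'$ is then $(q,p)$-unbreakable, so we can orient each tree edge away from a side of size at most $q$ and take a sink.

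Given $z$, let $X'$ be its bag together with $R$. This set is $(p+h,p)$-unbreakable in $G'$, whether or not $X$ was unbreakable. Each component $K$ of $G'-X'$ has $|N[K]|\le q+h$. Apply Lemma~\ref{lem:twins} to $G'$ and $X'$, with $q+h$ in place of $c$. The resulting graph is guaranteed to be unbreakable, and Theorem~\ref{thm:unbr} gives the answer.
\end{proof}

For a boundaried graph $(P,C)$ and $Y_1,Y_2\subseteq C$, let $\kappa_P(Y_1,Y_2)$ be the maximum number of disjoint $Y_1$--$Y_2$ paths in $P$. The function $\kappa_P$ is computable by augmenting paths in time $O(4^{|C|}(|C|+1)\|P\|)$. A family of such paths is a model of a pattern with at most $|C|$ vertices, all of them roots in $C$. So $(k,h')$-equivalent graphs have the same $\kappa$ when $h'\ge|C|$.

\begin{lemma}\label{lem:kappa}
Let $V(P)\cap V(Q)=V(P')\cap V(Q)=C$ and $\kappa_P=\kappa_{P'}$. If $X\subseteq V(Q)$ is $(c,p)$-unbreakable in $P\cup Q$, then it is $(c,p)$-unbreakable in $P'\cup Q$.
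\end{lemma}

\begin{proof}
Let $(A_1,A_2)$ be a separation of $P'\cup Q$ of order at most $p$. We have
\[\kappa_P(A_1\cap C,A_2\cap C)=\kappa_{P'}(A_1\cap C,A_2\cap C)\le|A_1\cap A_2\cap V(P')|.\]
By Menger's theorem, $P$ has a separation $(A_1',A_2')$ of at most this order with $A_i\cap C\subseteq A_i'$. The sets $(A_i\cap V(Q))\cup A_i'$ form a separation of $P\cup Q$ of order at most $p$. They contain $A_1\cap X$ and $A_2\cap X$, respectively. So one of these two sets has size at most $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
Compute the decomposition of Proposition~\ref{prop:lean}, root it, and add $R$ to every bag. Put $h'=p+h$. Adjacent bags now share at most $h'$ vertices, and every bag is $(h',p)$-unbreakable. Assign each edge of $G$ to the topmost node whose bag contains both its ends.

In this proof $\equiv$ means $(k,h')$-equivalence. By Theorem~\ref{thm:rep}(b) there is a computable $c\ge h'$ such that every graph with a boundary of size at most $h'$ is equivalent to one with at most $c$ vertices. For a boundary $C$, let $\mathcal L(C)$ be the list of all boundaried graphs $(O,C)$ with at most $c$ vertices. We write $\mathsf{ans}(J)$ for the answer to the instance $(J,R,\F,k)$.

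\medskip\noindent\textbf{Algorithm.}
Process the nodes from the leaves up. For a non-root node $x$, let $C_x$ be the intersection of its bag with its parent's bag; note that $R\subseteq C_x$. Processing $x$ produces a graph $P'_x\in\mathcal L(C_x)$.

When $x$ is reached, let $P_x$ consist of its bag, the edges assigned to $x$, and the graphs $P'_y$ of its children. If $x$ is not the root, do the following.
\begin{enumerate}
\item Compute $\kappa_{P_x}$ for the boundary $C_x$.
\item For each $O\in\mathcal L(C_x)$, run Lemma~\ref{lem:partial} on $P_x\cup O$, with $X$ the bag of $x$. Call $O$ \emph{certified} if an answer is returned.
\item By exhaustive search, choose $P'_x\in\mathcal L(C_x)$ such that $\kappa_{P'_x}=\kappa_{P_x}$ and $\mathsf{ans}(P'_x\cup O)=\mathsf{ans}(P_x\cup O)$ for all certified $O$.
\end{enumerate}
If $x$ is the root, run Lemma~\ref{lem:partial} on $P_x$, with $X$ the bag of $x$, and output its answer.

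The hypothesis of Lemma~\ref{lem:partial} holds in all calls: the closed neighborhood of each component outside the bag lies in $O$ or in some $P'_y$. A valid choice in Step~3 exists by Lemma~\ref{lem:replace}, namely any member of $\mathcal L(C_x)$ equivalent to $P_x$.

\medskip\noindent\textbf{Correctness.}
The \emph{current graph} is obtained from $G$ by substituting $P'_x$ for $P_x$ each time a node $x$ is processed. We maintain two invariants. The current graph has the same answer as $G$, and the bag of each unprocessed node is $(c,p)$-unbreakable in it.

When a non-root node $x$ is reached, write the current graph as $P_x\cup Q$ with $V(P_x)\cap V(Q)=C_x$. Let $O\in\mathcal L(C_x)$ be equivalent to $(Q,C_x)$. Then $\kappa_O=\kappa_Q$. By Lemma~\ref{lem:kappa}, the bag of $x$ is $(c,p)$-unbreakable in $P_x\cup O$, so $O$ is certified. Lemma~\ref{lem:replace} and Step~3 now give
\[\mathsf{ans}(P_x\cup Q)=\mathsf{ans}(P_x\cup O)=\mathsf{ans}(P'_x\cup O)=\mathsf{ans}(P'_x\cup Q).\]
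The bags of the other unprocessed nodes lie in $Q$. They remain unbreakable by Lemma~\ref{lem:kappa}, since $\kappa_{P'_x}=\kappa_{P_x}$. So both invariants are preserved. At the root, the current graph is $P_x$ and the bag is unbreakable in it. Hence the final call returns $\mathsf{ans}(G)$.

\medskip\noindent\textbf{Running time.}
The lists $\mathcal L(C_x)$ have bounded size. After renumbering the vertices of $P_x$ consecutively, node $x$ is processed in time linear in $\|P_x\|+1$. The size of $P_x$ is at most the size of the bag, plus the number of edges assigned to $x$, plus a bounded amount per child. The decomposition was computed in linear time, so these quantities sum to a bounded multiple of $\|G\|$. The total time is $f(k,h)\cdot(n+m)$ for a computable function $f$.
\end{proof}

\section{Conclusion and Future Directions}\label{sec:concl}

Theorems~\ref{thm:main} and~\ref{thm:rooted} give the optimal dependence on the input size for hitting topological minors. The dependence on $k$ remains far from understood. We do not know whether, for fixed $\F$, the problem is solvable on general graphs in time $2^{k^{O(1)}}n^{O(1)}$, let alone $2^{k^{O(1)}}n$. Two further questions are whether a solution can be constructed in linear time, and whether the cubic model-checking algorithm for disjoint-paths logic~\cite{SSSTV} can be made linear by the same method.

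\end{document}
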